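\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\p}{\partial}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\FF}{\mathcal F}
\newcommand{\MM}{\mathcal M}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}

\title{\sc Conservative systems on closed Lorentzian surfaces
possessing an integral polynomial in momenta}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

Two classical families of metrics of signature $(1,1)$ on the torus $T^2$ have
integrable geodesic flows. The first consists of the metrics with a Killing
field $K$, for instance
\begin{equation}
g=2\,dv\,(dr+s(r)\,dv)
\label{kil}
\end{equation}
with a periodic function $s$. They possess the linear integral $p_K=p(K)$. If
$s$ changes sign, some null curves of (\ref{kil}) spiral towards closed ones,
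so that $g$ is not conformal to a flat torus.

The second family consists of the Liouville metrics
\begin{equation}
g=2\bigl(X(u+v)+Y(u-v)\bigr)\,du\,dv
\label{lio}
\end{equation}
on the quotient of $\R^2$ by a lattice. With $H=\frac12g^{ij}p_ip_j$ they
possess the quadratic integral
\begin{equation}
F_2=p_u^2+p_v^2-2(X-Y)H .
\label{F2}
\end{equation}

By a {\it natural system} we mean a Hamiltonian $H=\frac12g^{ij}p_ip_j+U$, where
the metric $g$ and the potential $U$ are of class $C^\infty$. All integrals
below are polynomials in momenta with smooth coefficients. An integral is
{\it nontrivial} if it is not a polynomial in $H$. We call a Lorentzian metric
{\it oriented} if it is both time and space oriented. Every closed Lorentzian
surface is finitely covered by a torus with an oriented metric.

For Riemannian tori it was conjectured in \cite{KD}, \cite{BKF} that a
nontrivial integral is always accompanied by one of degree one or two. Partial
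results concern trigonometric conformal factors \cite{KD}, and flat metrics with
a potential in degrees up to five \cite{DK}, \cite{DKT}, \cite{Mir}. Bolsinov,
Matveev, Miranda and Tabachnikov \cite[Conjectures 3.2--3.4]{BMMT} state three
versions of the conjecture: for cubic integrals of geodesic flows, for natural
systems, and for natural systems with a flat metric. They then pose the same
three problems in signature $(1,1)$. In that signature the metrics with
integrals of degree one and two were classified by Matveev \cite{Mat}. We know
of no earlier classification in any higher degree.

Here we prove the three Lorentzian conjectures, in all degrees and without any
assumption on the conformal class.

\begin{theo}
Let $g$ be an oriented Lorentzian metric on $T^2$ and let $F$ be a nontrivial
homogeneous integral of its geodesic flow. Then one of the following holds.

(a) The metric is flat and $F$ is a polynomial in linear integrals.

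(b) There is a Killing field $K$ all of whose orbits are closed with period $1$,
and $F$ is a polynomial in $H$ and $p_K$.

(c) The metric has the form (\ref{lio}) and $F$ is a polynomial in $H$ and
$F_2$.
\label{main1}
\end{theo}

\begin{theo}
If a natural system on a closed connected Lorentzian surface possesses a
nontrivial integral, then it possesses a nontrivial quadratic integral. If it
possesses an integral of odd degree, then it possesses a nonzero linear
integral.
\label{main2}
\end{theo}

Some of our steps have counterparts in the method by which Selivanova \cite{Sel} constructed
quartic integrals on $S^2$. The extreme coefficient of $F$ is made equal to $1$
by a choice of coordinate, as in \cite{Kol}. The next coefficient and the metric
then become second derivatives of a single function. The distinguished
coordinate lives on a cylinder, whose ends have to be studied asymptotically,
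and potentials are handled by Maupertuis's principle. We use these steps to
prove rigidity. The ends are now closed null curves, and a derivative of
Selivanova's function becomes the coordinate $r$ of (\ref{kil}).

We also use an idea of Bialy and Mironov. They observed that the critical values
of $F$ on the fibres are Riemann invariants \cite{BM1}. They proved that the
complex ones are constant in degrees three and four on Riemannian tori
\cite{BM2}, and for a reduction of the Benney chain \cite{BM3}. Proposition
\ref{interior} is a statement of this kind. The main further ingredient is
Theorem \ref{refl}, a reflection principle for the periods of complex solutions
of the Hamilton--Jacobi equation. It depends on the signature, and we claim
nothing about Riemannian metrics.

Section 2 describes the coefficients of $F$ near closed null curves. Section 3
gives a criterion which decides whether $F$ reduces to a linear or to a
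quadratic integral. Theorems \ref{main1} and \ref{main2} are proved in
Section 4.

\section{Asymptotic behaviour of the coefficients}

In this section and the next, $g$ is an oriented metric on $T^2$ and $F$ is a
nontrivial homogeneous integral of {\it even} degree of its geodesic flow. We
use the standard fact that an integral which vanishes over an open subset of a
connected surface vanishes identically.

There is an atlas of null coordinates in which $g=2\lambda\,dx\,dy$ with
$\lambda>0$, and whose transition maps $x'(x)$, $y'(y)$ are increasing. Let
$\FF_1$ and $\FF_2$ be the foliations $x={\rm const}$ and $y={\rm const}$. The
complex covectors $\xi\,dx+\eta\,dy$ with $H=1$ are given by $\xi\eta=\lambda$.
On this level
$$F=\sum_{k\ {\rm even}}a_k(x,y)\,\xi^k$$
is a Laurent polynomial in $w=\xi^2$ with real coefficients. The condition
$\{F,H\}=0$ reads
\begin{equation}
\eta F_x+\xi F_y+\lambda_xF_\xi=0,
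\label{pde}
\end{equation}
that is,
\begin{equation}
\p_ya_k+\lambda\,\p_xa_{k+2}+(k+2)\lambda_xa_{k+2}=0 .
\label{rec}
\end{equation}
The tensors $a_k\p_x^k$ do not depend on the chart. In particular, $a_0$ is a
function on $T^2$.

Let $Z_1$ be the set of points over which $F$ has no pole at $\xi=\infty$, and
$Z_2$ the set over which it has no pole at $\eta=\infty$. If the pole at
$\xi=\infty$ has constant order $m>0$ on an open set, then $\p_ya_m=0$ there.
So
$$du=|a_m|^{-1/m}dx$$
is a closed form, independent of the chart. The pole at $\eta=\infty$ defines
$dv$ in the same way. Every statement about $Z_1$ has a counterpart for $Z_2$.

\begin{theo}
The order $m$ is constant on each component $B$ of $T^2\setminus Z_1$. If
$B\ne T^2$, then $B$ is an annulus bounded by closed leaves of $\FF_1$, and at
each of its two ends the functions $a_k|a_m|^{-k/m}$, $0\le k\le m$, tend to
constants $c_k$. On such an annulus $\FF_1$ determines $du$ up to a constant
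factor. The set $a_0(Z_1)$ has measure zero.
\label{asy}
\end{theo}

\noindent
{\em Proof.} We use the classical description of smooth oriented foliations of
the torus, see \cite{HH}. Either all leaves are dense, or the closed leaves form
a nonempty closed set. In the second case each component of the complement of
this set is an annulus in which every leaf spirals towards both boundary leaves.

On a connected open union of leaves let $m$ be the largest positive index with
$a_m\not\equiv0$, and put $m=0$ if there is none. Then $\p_ya_m=0$ there.

Suppose that the leaves are dense. If $m>0$, then $a_m$ has no zeros. If $m=0$,
then $a_0$ is constant. So the theorem holds in this case.

On a band of closed leaves we may take $y\in\R/{\bf Z}$. For $m>0$, integration
of (\ref{rec}) with $k=m-2$ gives
\begin{equation}
a_m\Bigl(\oint\lambda\,dy\Bigr)^m={\rm const}.
\label{band}
\end{equation}
Thus $a_m$ has no zeros on the closure of the band. In particular, if all leaves
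are closed, then $Z_1=T^2$ or the order of the pole is constant on $T^2$.

Now let $B$ be an annulus of spiralling leaves. We use a distortion argument of
the kind found in \cite{Kop}. A collar of an end of $B$ has null coordinates
$0\le x\le x_0$, $y\ge0$, with the identification $(x,y+1)\sim(\phi(x),y)$. Here
$\phi(0)=0$ and $\phi(x)<x$ for $x>0$. The sign of $\lambda$ in these
coordinates plays no role. We have
\begin{equation}
\lambda(x,y+j)=\lambda(\phi^j(x),y)\,(\phi^j)'(x),\qquad
a_k(x,y+j)=\frac{a_k(\phi^j(x),y)}{(\phi^j)'(x)^k}.
\label{hol}
\end{equation}
Let $I=[\phi^2(x_0),x_0]$ and let $l_j$ be the length of $\phi^j(I)$. Then
$\sum l_j<\infty$. The formula
$$\bigl(\log(\phi^j)'\bigr)'=\sum_{i<j}
\Bigl(\frac{\phi''}{\phi'}\circ\phi^i\Bigr)(\phi^i)'$$
shows first that $(\phi^j)'/l_j$ is bounded above and away from zero on $I$. By
induction on $\nu$ it then shows that $\|(\phi^j)'\|_{C^\nu(I)}\le C_\nu l_j$
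and that its right side converges in $C^\nu(I)$. Hence the maps
$\psi_j=(\phi^j-\phi^j(x_0))/l_j$ converge in $C^\infty$ to a diffeomorphism
$\psi:I\to[-1,0]$. Since $\psi_j\circ\phi$ is an affine function of
$\psi_{j+1}$, the map $\phi$ is affine in the coordinate $\psi$. It is the time
one map of an affine vector field $V$, which has no zeros on $I$.

By (\ref{hol}), $\int_0^\infty\|\lambda(\cdot,y)\|_{C^\nu(I)}\,dy<\infty$ for
all $\nu$. Descending induction in (\ref{rec}) shows that $a_k(\cdot,y)$
converges in $C^\infty(I)$ as $y\to\infty$, for $0\le k\le m$. Write the limit
tensor as $P_k(\psi)\p_\psi^k$. By (\ref{hol}) it is invariant under $\phi$, and
$$P_k(\psi)=\lim_{j\to\infty}l_j^{-k}\,a_k\bigl(\phi^j(x_0)+l_j\psi,\,0\bigr).$$
The coefficient $a_k$ is smooth up to $x=0$. So by Taylor's formula the
expression under the limit differs by $O(l_j)$ from a polynomial of degree at
most $k$. Therefore $P_k$ is a polynomial, and invariance under the affine map
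$\phi$ forces $P_k\p_\psi^k$ to be a constant multiple of $V^k$.

The tensor $a_m\p_x^m$ equals its limit, and every leaf of $B$ meets
$I\times\{0\}$. If $m=0$, it follows that $a_0$ is constant on $B$. If $m>0$, it
follows that $a_m$ has no zeros on $B$, that $du(V)$ is constant, and that the
limits $c_k$ exist. In both cases (\ref{hol}) shows that on the boundary leaves
of $B$ the function $a_0$ is constant and $a_k=0$ for $k>0$.

Suppose that both closed and spiralling leaves occur. A closed leaf which is not
interior to a band is a limit of boundary leaves of annuli, so it lies in $Z_1$.
By (\ref{band}) the bands lie in $Z_1$ as well. This proves all assertions
except the last one.

By the above, $a_0$ is constant on each spiralling annulus and on each closed
leaf contained in $Z_1$. There are countably many annuli, and countably many
closed leaves with $\phi'(0)\ne1$. On a closed leaf with $\phi'(0)=1$ the
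coefficient $a_{-2}$ is periodic, and (\ref{rec}) with $k=-2$ gives
$\oint\lambda\,\p_xa_0\,dy=0$. So such a leaf in $Z_1$ contains a critical point
of $a_0$, and Sard's theorem completes the proof.
\hfill$\Box$

\medbreak
To each end of an annulus we attach the even polynomial
$\Phi(\zeta)=\sum c_k\zeta^k$. Let $E$ be the union of $a_0(Z_1\cup Z_2)$ and of
the critical values of all these polynomials, for both foliations. It is the
union of a null subset of $\R$ and a countable set.

Let $D$ be the bundle over $T^2$ with fibre $0<\arg\xi<\pi/2$, that is,
${\rm Im}\,w>0$. Let $M$ be its boundary, with fibre $w\in\R\setminus\{0\}$. The
function $F$ is real on $M$. The function $G=\xi F_\xi$ does not depend on the
chart.

\begin{prop}
For $c\in\C\setminus E$ the set $S_c=\{F=c\}\subset D\cup M$ is a disjoint union
of relatively open and closed pieces with the following property. On each piece
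$G$ is bounded and has only finitely many limit values at infinity, none of
which is zero.
\label{pieces}
\end{prop}

\noindent
{\em Proof.} We measure $\xi$ and $a_k$ in a global null frame. If
$Z_1=\emptyset$, then $\xi$ is bounded on $S_c$. Otherwise let
$3\delta={\rm dist}(c,a_0(Z_1))$. Choose a large $R$ such that
$|\sum_{k<0}a_k\xi^k|<\delta$ for $|\xi|\ge R$. Choose a neighbourhood $N$ of
$Z_1$ on which $|a_0-c|>2\delta$ and $\sum_{k>0}|a_k|R^k<\delta$. Then $S_c$ has
no points with $|\xi|=R$ over $N$, and none with $|\xi|\ge R$ over $Z_1$.

All but finitely many components $B$ of $T^2\setminus Z_1$ lie in $N$. For each
$B\subset N$ we take the part of $S_c$ over $B$ with $|\xi|>R$ as a piece. These
pieces and their union are open and closed in $S_c$. We do the same for $\eta$,
and take the remainder of $S_c$ as one more piece.

Consider a sequence which goes to infinity in one piece. After passing to a
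subsequence, and possibly exchanging $\xi$ and $\eta$, we have $\xi\to\infty$
and the base points tend to an end of one of finitely many annuli. By Theorem
\ref{asy} the values $\zeta=|a_m|^{1/m}\xi$ are bounded, and any limit $\zeta_0$
satisfies $\Phi(\zeta_0)=c$. The corresponding limit of $G$ is
$\zeta_0\Phi'(\zeta_0)$. It is nonzero, because $\Phi$ is even and $c$ is not a
critical value of $\Phi$.
\hfill$\Box$

\section{A criterion for the reducibility}

By a {\it critical point} we mean a point of $D\cup M$ at which $F_\xi=0$ and
whose base point is not in $Z_1\cap Z_2$. It has finite multiplicity in its
fibre.

If $\xi(x,y)$ is a simple root of $F=c$, then (\ref{pde}) gives
$\eta\xi_x+\xi\xi_y=\lambda_x$, that is, $\xi_y=\eta_x$. So the form
$\alpha=\xi\,dx+\eta\,dy$ is closed.

\begin{prop}
At every critical point in $D$ we have $dF=0$.
\label{interior}
\end{prop}

\noindent
{\em Proof.} Let $c\notin E\cup\R$ be a regular value of $F:D\to\C$. Then $S_c$
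is a surface without boundary. By (\ref{pde}), $F_x$ and $G$ have no common
zeros on it. Put $\theta=\xi\,dx-\eta\,dy$. Since $\xi/\eta$ is not real, $dx$
and $dy$ are linear combinations of $\theta$ and $\bar\theta$. Equation
(\ref{pde}) shows that on $S_c$
$$F_x\,\theta+G\,(d\xi-\lambda_x\xi^{-1}dy)=0 .$$
The zeros of $G$ are nowhere dense in $S_c$, because at these points
$dx=dy=0$ on $S_c$, while the projection to $T^2$ has finite fibres. Hence
$$\beta=\frac{\theta}{G}=-\frac{d\xi-\lambda_x\xi^{-1}dy}{F_x}$$
is a smooth form on $S_c$. We have $\beta\wedge\bar\beta\ne0$: where $G\neq 0$
the functions $x,y$ are local coordinates, and where $G=0$ the function $\xi$ is
a local coordinate and $\beta=-d\xi/F_x$.

Give $S_c$ the complex structure in which $\beta$ has type $(1,0)$. On $S_c$ the
forms $dx$, $dy$, and hence $d\theta$, are locally $O(|G|)$. So
$dG\wedge\beta=d\theta-G\,d\beta=O(|G|)$, which means that
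$|\bar\p G|\le C|G|$ locally. By the similarity principle \cite[Ch.~III]{Vek},
such a function is locally the product of a holomorphic function and a
continuous function without zeros. Thus the zeros of $G$ are isolated and have
positive index.

On each piece from Proposition \ref{pieces} the map $G$ is proper over the
complement of a finite subset of $\C\setminus\{0\}$. It has a degree there, and
this degree is zero because $G$ is bounded. So $G$ has no zeros on $S_c$. By
Sard's theorem, the values of $F$ at the critical points in $D$ form a null
subset of $\C$.

Suppose now that $dF\ne0$ at a critical point in $D$. Then $F_x\ne0$ near it.
Among the nearby critical points choose one of least multiplicity. It lies on a
smooth branch $\xi_0(x,y)$ of critical points. The critical value $\rho(x,y)$
satisfies $d\rho=F_x\xi_0^{-1}\theta$, so it is a local diffeomorphism to $\C$.
This is a contradiction.
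\hfill$\Box$

\begin{prop}
A critical point in $M$ at which $dF\ne0$ satisfies $F_{ww}\ne0$.
\label{nocusp}
\end{prop}

\noindent
{\em Proof.} In the variable $w$ equation (\ref{pde}) reads
\begin{equation}
\lambda F_x+wF_y+2\lambda_xwF_w=0 .
\label{pdew}
\end{equation}
So $F_y\ne0$ at the given point $(q,w_0)$. Suppose that $F_w(q,\cdot)$ has a
zero of order $\mu\ge2$ at $w_0$, and put $e=\lambda\p_x+w_0\p_y$.
Differentiating (\ref{pdew}) in $w$, we get $eF_w=-F_y\ne0$. The leading terms
of $F_w(q+\tau e,w)$ are therefore $b(w-w_0)^\mu+b'\tau$, with real nonzero $b$
and $b'$. For small $\tau$ of a suitable sign this function has a zero near
$w_0$ in the upper half-plane. There $dF=0$ by Proposition \ref{interior}.
Letting $\tau\to0$, we get a contradiction.
\hfill$\Box$

\medbreak
Call $c\in\R\setminus E$ {\it generic} if it is a regular value of $F|_M$ and is
not the value of ${\rm Re}\,F$ at any critical point in $D$. By Proposition
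\ref{interior} and Sard's theorem, almost every real number is generic. A
{\it fold} is a critical point in $M$ with a generic value.

By Proposition \ref{nocusp}, near a fold the critical points form a graph
$w=w_0(q)$, and the critical value $\rho(q)$ has $d\rho\ne0$. So the folds with
a given value form a curve. Its components are compact by Proposition
\ref{pieces}, and we call them {\it caustics}. By (\ref{pdew}), a caustic
projects to a closed immersed curve tangent to $\lambda\p_x+w_0\p_y$. This curve
is transversal to both null foliations. The {\it sign} $\varepsilon=\pm1$ of the
caustic is the sign of $w_0$.

Let $(q,w_0)$ be a fold with value $c_0$. For nonreal $c$ near $c_0$, exactly
one of the two roots of $F(q,w)=c$ near $w_0$ lies in $D$. Continue this root
along $c=c_0+it$ and along $c=c_0-it$, $0<t<\infty$. It meets no critical point,
since $c_0$ is generic. It cannot reach $\R\cup\{\infty\}$, where $F$ is real or
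infinite. We obtain two arcs in the upper half-plane, the {\it rays} of the
fold. Each ray ends at a pole of $F(q,\cdot)$.

\begin{theo}
Let $C$ be a caustic of sign $\varepsilon$. Then $C$ does not pass over
$Z_1\cup Z_2$, and the two poles have the same order $m$ along $C$. At every
point of $C$ one ray ends at $w=\infty$ and the other at $w=0$. There is
$\varphi\in(0,\pi/2)$ such that on these rays, respectively,
$$\alpha\sim e^{i\varphi}t^{1/m}du,\qquad
\alpha\sim e^{-i\varphi}t^{1/m}dv\qquad(t\to\infty).$$
The periods $J(c)=\oint_C\alpha$ on the two rays satisfy
\begin{equation}
J(c)=\varepsilon\,\overline{J(\bar c)},
\label{schw}
\end{equation}
and $\oint_Cdu=\varepsilon\oint_Cdv\ne0$.
\label{refl}
\end{theo}

\noindent
{\em Proof.} For nonreal $c$ near $c_0$, the root chosen above defines a closed
form $\alpha$ on a fixed neighbourhood of $C$ in the surface of critical points.
Its period $J(c)$ is holomorphic in two half-discs. Let $c_1$ be real and close
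to $c_0$. We may compute $J(c)$ on the closed curve $\rho=c_1$ near $C$. As
$c\to c_1$ from either side, the root on this curve tends to $w_0$. The limit of
$J$ is thus the same from both sides. It is real if $\varepsilon=1$ and
imaginary if $\varepsilon=-1$. So the holomorphic function
$J(c)-\varepsilon\overline{J(\bar c)}$ has zero boundary values on an interval,
and it vanishes. By analytic continuation, (\ref{schw}) holds along the whole
rays.

Suppose that a ray over a point $q$ of $C$ ends at $w=\infty$. Then
$q\notin Z_1$. By Theorem \ref{asy} we have
$F=\pm\zeta^{m}(1+O(\zeta^{-2}))$ uniformly near $q$, where
$\xi\,dx=\zeta\,du$. So $\zeta\sim e^{i\varphi}t^{1/m}$ on the ray, with
$e^{im\varphi}=\pm i$. Since $m$ is even, $0<\varphi<\pi/2$. The point of the
ray with a fixed large $t$ depends continuously on $q$. Hence the same
asymptotic formula holds uniformly for all nearby points of $C$. The pole $w=0$
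is treated in the same way, with $\arg\eta=-\arg\xi$.

Since $C$ is connected, each of the two rays ends at the same pole all along
$C$, and its period satisfies
$$J\sim e^{i\varphi}t^{1/m}\oint_Cdu\qquad\mbox{or}\qquad
J\sim e^{-i\varphi'}t^{1/m'}\oint_Cdv,\qquad 0<\varphi,\varphi'<\frac{\pi}2 .$$
These integrals are nonzero by transversality. If both rays ended at the same
pole, (\ref{schw}) would make the sum of two angles from $(0,\pi/2)$ a multiple
of $\pi$. So they end at different poles, and $C$ avoids $Z_1$ and $Z_2$. Now
(\ref{schw}) gives $m=m'$, $\varphi=\varphi'$ and
$\oint_Cdu=\varepsilon\oint_Cdv$.
\hfill$\Box$

\begin{coro}
Over any point of $T^2$ there is at most one fold of each sign.
\label{one}
\end{coro}

\noindent
{\em Proof.} Let $w_1$, $w_2$ be folds of the same sign with $|w_1|<|w_2|$. The
ray from $w_1$ to $\infty$ and the ray from $w_2$ to $0$ must meet in the upper
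half-plane. They are then lifts of one half-line through one point, so they
coincide. This is impossible.
\hfill$\Box$

\medbreak
The criterion is the existence of a point with two folds. The next two theorems
treat the two possibilities.

\begin{theo}
If some point carries two folds, then $Z_1=Z_2=\emptyset$, the metric has the
form (\ref{lio}) in the coordinates $u,v$, and $F$ is a polynomial in $F_2$ on
the level $H=1$.
\label{two}
\end{theo}

\noindent
{\em Proof.} By Corollary \ref{one}, the caustics $C_+$, $C_-$ through these
folds have opposite signs. So all crossings of their projections have the same
orientation, and their intersection number is not zero. They cannot lie in one
annulus, and Theorems \ref{asy} and \ref{refl} give $Z_1=Z_2=\emptyset$. Thus
$u,v$ identify $T^2$ with a quotient of $\R^2$ by a lattice. We use them as null
coordinates. By the asymptotic formulas of Theorem \ref{refl}, the two extreme
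coefficients of $F$ have the same sign. We may assume that
$F=\xi^m+\dots+\eta^m$. We shall prove that $F$ is symmetric in $\xi$ and $\eta$.

\medbreak
{\it Step 1. Global roots.} By Proposition \ref{interior} and Sard's theorem for
${\rm Re}\,F$ and ${\rm Im}\,F$, the critical values in $D$ form a totally
disconnected set. Along a path in $T^2$ the zeros of $F_w$ can be numbered
continuously. A zero in $D$ with a nonreal value keeps this value, and so stays
in $D$. Hence the nonreal critical values are the same over all points. Together
with their conjugates they form a finite set $E_0$.

For $c\notin\R\cup E_0$ the projection $S_c\to T^2$ is a covering. For large
$|\zeta|$ let $\alpha_1(\zeta)$ and $\alpha_2(\zeta)$ be the roots of
$F=\zeta^m$ with $\xi\sim\zeta$ and with $\eta\sim\zeta$. They are closed forms
on $T^2$, holomorphic in $\zeta$. So the covering is trivial for large $|c|$,
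and by continuity it is trivial for all $c\notin\R\cup E_0$. Let $\MM$ be the
set of the sheets of all these coverings. It is a Riemann surface, with local
coordinate $c$, whose points are closed forms. Evaluation at any $q\in T^2$
identifies $\MM$ with $D_q\setminus F^{-1}(\R\cup E_0)$.

\medbreak
{\it Step 2. Periods.} Let $\alpha$, $\alpha'$ be elements of $\MM$, or uniform
limits of such elements. Then
$\alpha-\alpha'=(\xi-\xi')\bigl(du-\lambda(\xi\xi')^{-1}dv\bigr)$. If the two
forms have equal periods, the integral of
$(\alpha-\alpha')\wedge\overline{(\alpha-\alpha')}$ vanishes, that is,
$$\int_{T^2}|\xi-\xi'|^2\,\lambda\,
\frac{{\rm Im}(\xi\xi')}{|\xi\xi'|^2}\,du\,dv=0 .$$
The integrand is nonnegative. So at each point either $\alpha=\alpha'$, or both
forms are real, or both are imaginary. In particular, an element of $\MM$ is
determined by its periods $J_\pm$ over $C_\pm$.

By Theorem \ref{refl}, each of the two identities
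$J_\pm(\alpha_1(\zeta))=\pm\overline{J_\pm(\alpha_2(\bar\zeta))}$ holds on a
curve in the $\zeta$-plane. So both hold for all large $\zeta$. Any element of
$\MM$ can be continued to large $|c|$. Hence for every $\alpha\in\MM$ there is
$\alpha^*\in\MM$ with
$$F(\alpha^*)=\overline{F(\alpha)},\qquad
J_\pm(\alpha^*)=\pm\overline{J_\pm(\alpha)} .$$
It is unique, and $*$ is an antiholomorphic involution with
$\alpha_1(\zeta)^*=\alpha_2(\bar\zeta)$. By the asymptotic formulas of Theorem
\ref{refl}, it exchanges the two rays of every fold.

\medbreak
{\it Step 3. Crossing the real axis.} Fix a generic $c$. An {\it upper} or
{\it lower family} is a path in $\MM$ with the values $c+it$ or $c-it$, $t>0$.
As $t\to0$, a family converges uniformly to a continuous section of $D\cup M$.
Indeed, its cluster set over each point is connected and consists of roots of
$F=c$. We claim the following.

\smallskip
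$(*)$ {\it If the limits of an upper family $\alpha^+$ and a lower family
$\alpha^-$ agree at some point, then either $\alpha^-=(\alpha^+)^*$ or the
limits agree everywhere.}
\smallskip

A common value in $D$ is a simple root, so the limits agree near its base point.
A common value in $M$ is not a simple root, since near a simple real root $F$
maps $D$ into one half-plane. So it is a fold, the two families are its rays,
and $\alpha^-=(\alpha^+)^*$. If this never happens, the set where the limits
agree is open and closed. This proves $(*)$.

Suppose that the limits of $\alpha^+$ and $\alpha^-$ agree at $q$. We show that
the limits of $(\alpha^+)^*$ and $(\alpha^-)^*$ also agree at $q$. This is clear
if $\alpha^-=(\alpha^+)^*$. Otherwise the first two limits agree everywhere, so
the last two have equal periods. If they agreed nowhere, their difference would
be, by Step 2, a real or an imaginary exact form without zeros. No such form
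exists on $T^2$. So they agree somewhere, and by $(*)$ everywhere.

\medbreak
{\it Step 4. The symmetry.} Fix $q$ and regard $*$ as a map $w\mapsto w^*$ of
$D_q\setminus F^{-1}(\R\cup E_0)$. It satisfies $F(w^*)=\overline{F(w)}$. So it
is locally bounded in $D_q$, and it has continuous one-sided limits on the
analytic arcs of $F^{-1}(\R)$. By Step 3 these limits agree on a dense subset of
each arc. By Morera's theorem and removal of isolated singularities, $*$ extends
to an antiholomorphic involution of the upper half-plane. Since
$\alpha_1(\zeta)^*=\alpha_2(\bar\zeta)$, we have $w^*\sim\lambda^2/\bar w$ as
$w\to\infty$. Hence $w^*=\lambda^2/\bar w$, and
\begin{equation}
F(\lambda^2/w)=F(w).
\label{sym}
\end{equation}

Let $a$ be the common coefficient of $\xi^{m-2}$ and $\eta^{m-2}$. Equation
(\ref{rec}) and its counterpart give
\begin{equation}
a_v=-m\lambda_u,\qquad a_u=-m\lambda_v .
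\label{wave}
\end{equation}
So $\lambda=X(u+v)+Y(u-v)$ and $a=-m(X-Y)$, and $F_2$ is an integral on $T^2$.
On the level $H=1$ the difference $F-F_2^{m/2}$ is a symmetric solution of
(\ref{pde}) of smaller order. Its extreme coefficient depends neither on $v$
nor, by symmetry, on $u$. By induction, $F$ is a polynomial in $F_2$.
\hfill$\Box$

\begin{theo}
Suppose that $g$ is not flat and that no point carries two folds. Then there is
a Killing field $K$ on $T^2$ all of whose orbits are closed with period $1$, and
every $K$-invariant homogeneous integral is a polynomial in $p_K$ on the level
$H=1$. The integral $F$ is $K$-invariant.
\label{simple}
\end{theo}

\noindent
{\em Proof.} {\it Step 1. Coordinates.} Let $A$ be a component of
$T^2\setminus Z_2$. With $y=v$ we write
$$F=\pm(\eta^m+ms\,\eta^{m-2}+\dots),$$
where $s$ is a function on $A$. The counterpart of (\ref{rec}) is
$s_x+\lambda_v=0$. As in \cite{Sel}, this means that locally $\lambda=f_{xv}$
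and $s=-f_{vv}$ for a function $f$. Put $r=f_v$. The closed form
$dr=\lambda\,dx-s\,dv$ is defined on all of $A$. In the coordinates $r,v$ we
have
$$g=2\,dv\,(dr+s\,dv),\qquad p_r=1/\eta,\qquad p_v=\eta+s/\eta .$$
With $z=\eta^2$, the condition $\{F,H\}=0$ becomes
\begin{equation}
F_v+(z-s)F_r-2s_r\,zF_z=0 .
\label{ev}
\end{equation}

Let $A'$ be the dense open subset of $A$ on which the order of $F_z$ at $z=0$
and the multiplicities of its other zeros are locally constant. At a point of
$A'$ consider the rational function $L=F_r/F_z$ of $z$, which plays the role of
the L\"owner field in \cite{GT}. We have $L(\infty)=2s_r$. We also have
$L(0)=0$. This is clear if $F$ has a pole at $z=0$. Otherwise the point is
interior to $Z_1$, and $a_0$ is locally constant by Theorem \ref{asy}, which
again gives $L(0)=0$.

Near a zero $z_0$ of $F_z$ write $F=\rho+(z-z_0)^\mu\tilde F$, where
$\tilde F\ne0$. We see that $L$ is regular at $z_0$ unless $d\rho\ne0$. If
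$d\rho\ne0$, then $z_0$ is a simple real zero, by Propositions \ref{interior}
and \ref{nocusp}. There is at most one such zero, since otherwise a nearby point
would carry two folds. So there are two possibilities. Either $L=0$, and then
$F_r=F_v=0$ for all $z$. Or $L=2s_rz/(z-z_0)$ with $s_r\ne0$, and then
(\ref{ev}) gives
\begin{equation}
F_v+(z_0-s)F_r=0\qquad\mbox{for all }z .
\label{sw}
\end{equation}
A point of the second kind is a limit of points carrying folds.

\medbreak
{\it Step 2. Killing fields on $A$.} Let $C$ be a caustic over $A$. By
continuity (\ref{sw}) holds along $C$, and by (\ref{ev}) the vector
$\p_v+(z_0-s)\p_r$ is tangent to $C$. So all coefficients of $F$ are constant
along $C$, and hence so are $s$ and $z_0$. Thus $C$ projects to a closed
straight line, with slope $\kappa=\oint_Cdr\big/\oint_Cdv$.

Different caustics have disjoint projections, so their homology classes are
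proportional. All caustics over $A$ therefore have the same slope $\kappa$. By
Step 1 and continuity, $\p_v+\kappa\p_r$ annihilates all coefficients of $F$ on
$A$. In particular it annihilates $s$, so it is a Killing field. If there is no
caustic over $A$, then $ds=0$, the metric is flat on $A$, and the same
conclusion holds for every $\kappa$. All this applies also to the components of
$T^2\setminus Z_1$.

The set $Z_1\cap Z_2$ has no interior, because $F$ is nontrivial. Since $g$ is
not flat, a caustic $C$ exists. Its projection is a closed orbit of
$\p_v+\kappa\p_r$. This orbit is not contractible, being transversal to $\FF_2$.
The form $dr-\kappa\,dv$ is exact near it, so the nearby orbits are closed, with
the same period $\oint dv$. Let $K$ be the multiple of this field with period
$1$.

Put $P=p_v+\kappa p_r=\eta+(s+\kappa)/\eta$. Near $C$ there is an open set on
which $s_r\ne0$ and $s+\kappa\ne0$. There any homogeneous integral can be
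written on the level $H=1$ as
$$Q_1(P)+Q_2(P)\sqrt{P^2-4(s+\kappa)},$$
where the polynomials $Q_1$, $Q_2$ depend on the base point. If the integral is
$K$-invariant, then for large $\eta$ it is a function of $P$ alone. The branch
points of the square root vary with the base point. So $Q_2=0$, and $Q_1$ has
constant coefficients. In particular, $F=Q(p_K)$ near $C$ for an even polynomial
$Q$. It remains to extend $K$ to $T^2$, since identities between integrals then
extend as well.

\medbreak
{\it Step 3. Extension.} Pass to the cylinder which covers $T^2$ and whose
fundamental group is generated by the closed orbit just found. Let $W$ be a
maximal open annulus around this orbit to which $K$ extends as a Killing field
with closed orbits of period $1$, all homologous to the first one. On $W$ we
have $F=Q(p_K)$. So $K$ is bounded with respect to any Riemannian metric lifted
from $T^2$.

Suppose that $q_j\in W$ converge to a point $q\notin W$. The orbits $\gamma_j$
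through $q_j$ stay in a compact set. Since $K$ is a Killing field,
$\nabla K=\chi\,\Pi$, where $\chi$ is a function and $\Pi$ acts as $+1$ and $-1$
on the two null directions. Moreover, up to sign, $d\chi$ is the contraction of
the curvature form with $K$. So $\chi$ is a constant $\chi_j$ on $\gamma_j$, and
$\pm(\chi_j-\chi_1)$ is the total curvature between $\gamma_1$ and $\gamma_j$.
Hence the $\chi_j$ are bounded.

A subsequence of the $\gamma_j$ therefore converges smoothly to a closed
solution $\gamma$ of an equation
$\nabla_{\dot\gamma}\dot\gamma=\chi\Pi\dot\gamma$, passing through $q$. It is
not contractible, so $\dot\gamma\ne0$. Each null component of $\dot\gamma$
satisfies a linear homogeneous equation. So $\gamma$ is everywhere transversal
to one of the null foliations, say to $\FF_2$. Along $\gamma$ we have
$F=Q(p_{\dot\gamma})$. Thus $\gamma$ lies over a component $A_1$ of
$T^2\setminus Z_2$.

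Use the coordinates $r,v$ of $A_1$. Comparison of the two highest coefficients
in $F=Q(p_K)$ shows that $K$ has constant components on the part of $W$ between
$\gamma_j$ and $\gamma$, for large $j$. Its orbits are closed and homologous to
$\gamma$, so its slope is $\kappa_1=\oint_\gamma dr\big/\oint_\gamma dv$. The
class of $\gamma$ is proportional to that of every caustic. By Step 2,
$\p_v+\kappa_1\p_r$ is a Killing field on all of $A_1$, and its orbits near
$\gamma$ are closed with a common period. So $K$ extends across $\gamma$,
contrary to the choice of $W$.

Thus $K$ is defined on the whole cylinder. The total curvature of a Lorentzian
torus is zero, so the curvature of $g$ is not constant. Hence the Killing fields
of the cylinder form a one-dimensional space. A covering transformation
preserves the period and the homology class of the orbits, so it preserves $K$.
\hfill$\Box$

\section{Smooth systems on closed surfaces}

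\noindent
{\em Proof of Theorem \ref{main1}.} A closed flat Lorentzian manifold is
complete \cite{Car}. An isometry of the Minkowski plane which preserves both
orientations and has no fixed point is a translation. So if $g$ is flat, $T^2$
is the quotient of this plane by a lattice. Integrals on the plane have
polynomial coefficients \cite{Tho}, and periodic polynomials are constant. This
gives (a).

Let $g$ be not flat. If $F$ has even degree, Theorems \ref{two} and \ref{simple}
give (c) or (b) on the level $H=1$. By homogeneity they hold everywhere.

If $F$ has odd degree, we apply Section 3 to $F^2$. Suppose that a point carries
two folds of $F^2$. By (\ref{sym}) and Corollary \ref{one}, they are
$w=\pm\lambda$, that is, $\xi=\pm\eta$. Over this point
$F(\eta,\xi)=\pm F(\xi,\eta)$. Since $F$ is odd, it vanishes at one of the two
folds. There $d(F^2)=0$, contrary to the definition of a fold. So Theorem
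\ref{simple} applies. The field $K$ preserves $F^2$, hence also $F$, and we
obtain (b).
\hfill$\Box$

\medbreak
\noindent
{\em Proof of Theorem \ref{main2}.} Assume first that $g=2\Lambda\,dx\,dy$ is an
oriented metric on $T^2$. The even and odd parts of an integral are integrals.
So we may take $F$ to be nontrivial and either even or odd, and odd for the
second assertion.

For $h>\max U$ consider the metric $g_h=(h-U)g$. The level $H=h$ is given by
$\xi\eta=\lambda_h$, where $\lambda_h=(h-U)\Lambda$. By Maupertuis's principle,
the restriction of $F$ to this level extends to a homogeneous integral $F_h$ of
the geodesic flow of $g_h$. Its coefficients $a_k$ are polynomials in $h$, and
$F_h$ is nontrivial for all but finitely many $h$. In the odd case, the objects
$Z_1$, $Z_2$, $a_k$, $du$, $dv$ below are those of $F_h^2$.

After discarding countably many $h$, the orders of the poles on each spiralling
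annulus, or on the whole torus, do not depend on $h$. Then $Z_1$ and $Z_2$ do
not depend on $h$. We claim that on each component of $T^2\setminus Z_1$ the
form $du$ depends on $h$ only through a constant factor. On an annulus this is
part of Theorem \ref{asy}. If the leaves of $\FF_1$ are dense, the ratio of two
such forms is constant along leaves, hence constant. If all leaves are closed,
(\ref{band}) gives
$$a_m(h,x)\Bigl(\oint\Lambda\,dy\Bigr)^m\bigl(h-\bar U(x)\bigr)^m=C(h),\qquad
\bar U=\frac{\oint U\Lambda\,dy}{\oint\Lambda\,dy},$$
with a nonzero polynomial $C$. So $\bar U(x)$ is a root of $C$ and is constant,
and $du$ is proportional to $(\oint\Lambda\,dy)\,dx$. This proves the claim, and
the same holds for $dv$.

One case of Theorem \ref{main1} occurs for uncountably many $h$.

In case (a), $F_h$ has constant coefficients in flat coordinates, and we may
assume that $Z_1=\emptyset$. The field $K$ tangent to $\FF_2$ with $du(K)=1$ is
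parallel for $g_h$. Up to a constant factor it does not depend on $h$.

In case (b), two values of $h$ give Killing fields whose orbits have the same
homology class $\omega$. Since $F_h$ is a polynomial in $p_K$, the field $K$ is
tangent to $\FF_1$ on $Z_1$. On each component of $T^2\setminus Z_1$ the
function $du(K)$ is constant, and so equals $\oint_\omega du$. The same holds
for $\FF_2$. These conditions determine $K$, so the two fields coincide.

In both cases one field $K$ preserves $g_h$ for two values of $h$. Then it
preserves $g$ and $U$, and $p_K$ is an integral of the natural system.

Case (c) occurs only for even $F$. Two values of $h$ give caustics $C_+$ in the
same homology class. The relation $\oint_{C_+}du=\oint_{C_+}dv\neq 0$ shows that
they give the same coordinates $u,v$, up to a common factor and a shift. In
these coordinates, by (\ref{wave}), the system
$$\p_vb_h=-2\,\p_u\lambda_h,\qquad \p_ub_h=-2\,\p_v\lambda_h$$
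has a solution $b_h$ on $T^2$ for these two values. Since $\lambda_h$ is affine
in $h$, it has a solution $b_h=hb'+b''$ for all $h$. Then
$p_u^2+p_v^2+b'H+b''$ is an integral of the natural system. Its quadratic part
is positive on nonzero null covectors.

\medbreak
For an arbitrary closed surface, apply the above on a finite regular covering
with an oriented metric. Average $p_K^2$, or the quadratic integral just found,
over the covering group. The quadratic part of the average is nonnegative and
not identically zero on null covectors. So the average is a nontrivial quadratic
integral on the given surface.

Finally let $F$ be odd. Suppose that $K$ is, up to a factor, the only Killing
field on the covering which preserves $U$. Each covering transformation sends
$K$ to $\pm K$. On a suitable energy level $F$ is a nonzero odd Laurent
polynomial in $p_K$ with constant coefficients. So the sign is $+$, and $p_K$
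descends.

If there are two independent Killing fields preserving $U$, then $U$ is
constant, $g$ is flat and $F$ has constant coefficients. The linear parts of the
covering transformations form a finite subgroup of $O(1,1)$. It does not contain
$-1$, because $F$ is odd. So it is trivial or generated by one reflection, and
it fixes a nonzero vector. This vector gives the required linear integral.
\hfill$\Box$

\end{document}
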